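# There are no cardinal preserving embeddings of the universe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if $j:V\to N$ is a nontrivial elementary embedding into an inner model, then a proper class of cardinals of $N$ are not cardinals. This answers a question of Caicedo and confirms a conjecture of Goldberg. We also show that if there is a proper class of strongly compact cardinals, then there is no nontrivial elementary embedding between any two inner models that are correct about cardinals. Under that hypothesis, this answers two questions of Eskew and Friedman.

## 1. Introduction

Kunen [9] proved that there is no nontrivial elementary embedding $j:V\to V$. How close to $V$ can the domain and target of an embedding be? Caicedo [1] asked whether there can be a nontrivial elementary $j:M\to N$ between inner models that have the same cardinals as $V$, and in particular whether this can happen with $M=V$ or $N=V$. Such an embedding is called *cardinal preserving*. Eskew and Friedman [2, Question 1(1),(2)] asked whether a self-embeddable inner model can be correct about cardinals, or about cofinalities.

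The best previous results are the following.

* **The case $N=V$.** Goldberg and Thei [6] proved in ZFC that there is no cardinal preserving $j:M\to V$.
* **The case $M=V$.** Goldberg refuted cardinal preserving $j:V\to N$ under the Ultrapower Axiom [5], and under a proper class of strongly compact cardinals [3]. Extending ideas of Caicedo and Woodin, he showed that such an embedding implies the consistency of a strongly compact cardinal, and he tentatively conjectured that it is inconsistent with ZFC [4]. This is stated as open in [6].
* **Arbitrary $M$ and $N$.** Hamkins, Kirmayer and Perlmutter [8] ruled out embeddings between models that are eventually correct about stationary sets.

We settle the case $M=V$.

**Theorem A (ZFC).** *Let $j:V\to N$ be a nontrivial elementary embedding into an inner model. Then a proper class of cardinals of $N$ are not cardinals.*

*More precisely, let $\kappa$ be a strong limit cardinal with $j[\kappa]\subseteq\kappa<j(\kappa)$, for example the critical point of $j$. Let $\lambda=\sup_n j^n(\kappa)$. Then some cardinal of $N$ between $\kappa$ and $\beth_{\lambda^+}$ is not a cardinal.*

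Together with [6], this shows that $V$ can be neither the domain nor the target of a cardinal preserving embedding. Our second theorem extends Goldberg's theorem in [3] from $M=V$ to arbitrary domains.

**Theorem B.** *Suppose there is a proper class of strongly compact cardinals. Let $M$ and $N$ be inner models all of whose sufficiently large cardinals are cardinals. Then every elementary embedding $j:M\to N$ is the identity.*

A model that is correct about cofinalities is correct about cardinals. So, granting these large cardinals, Caicedo's general question and both questions of Eskew and Friedman have negative answers.

**The idea.** Suppose $j:V\to N$ is cardinal preserving. At suitable singular cardinals $\gamma$ with $j[\gamma]\subseteq\gamma<j(\gamma)$, the embedding produces a failure of compactness for transversals at $\gamma^+$. By elementarity, $N$ has such failures at many cardinals strictly inside intervals of the form $(\gamma,j(\gamma))$. These failures are upward absolute to $V$. But inside those intervals $j$ behaves like a strong compactness embedding, so applying $j$ a second time gives a contradiction.

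Beyond basic facts about elementary embeddings and cardinal arithmetic, we use two classical theorems.

* **Silver's theorem** [12]. If $\gamma$ is a singular strong limit cardinal of uncountable cofinality and $2^\nu=\nu^+$ for stationarily many $\nu<\gamma$, then $2^\gamma=\gamma^+$.
* **Solovay's theorem** [13]. If $\varepsilon$ is strongly compact and $\theta\ge\varepsilon$ is regular, then $\theta^{<\varepsilon}=\theta$. This is used only for Theorem B.

## 2. Preliminaries

As usual for results of this kind, $M$, $N$ and $j$ may appear as predicates in Separation and Replacement. An inner model is a transitive proper class model of ZFC. Notions without a superscript are computed in $V$. For background, see [7].

Let $\kappa$ be an infinite cardinal, and let $\Omega>\kappa$ be a limit cardinal or $\mathrm{Ord}$. An inner model $W$ is *correct on $[\kappa,\Omega)$* if every $W$-cardinal in this interval is a cardinal. In that case, for every cardinal $\eta\in[\kappa,\Omega)$ and every $x\in W$,

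$$(\eta^+)^W=\eta^+,\qquad |x|^W\le\eta\iff |x|\le\eta .$$

We use these facts without comment.

### Suprema and hulls

Let $j:M\to N$ be an elementary embedding between inner models. If $c\in M$ is an increasing cofinal map from a limit ordinal $\sigma$ to $\eta$, then

$$j(c)\restriction\sup j[\sigma]\ \text{ is increasing and cofinal in }\ \sup j[\eta]. \tag{1}$$

For an infinite cardinal $\delta$, put

$$X_\delta=\{j(f)(a): f\in M \text{ is a function on }\delta,\ a<\delta\}.$$

Then $\operatorname{ran}(j)\cup\delta\subseteq X_\delta\prec N$. Indeed, Gödel pairing lets us represent finitely many elements of $X_\delta$ using the same $a$. Choosing witnesses coordinatewise in $M$ then verifies the Tarski–Vaught criterion.

**Lemma 1.** *Let $\eta$ be an infinite cardinal, and suppose $\mu=\sup j[\eta]$ belongs to $X_\delta$. For every $\beta\in[\eta,(\eta^+)^M)$ there is a bijection $\pi\in X_\delta$ from $\mu$ onto an ordinal such that $\pi[j[\eta]]$ has order type $\beta$.*

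*Proof.* Let $R\in M$ be a wellorder of $\eta$ of type $\beta$. Let $\pi$ be the transitive collapse map of the restriction of $j(R)$ to $\mu$. It is definable in $N$ from $j(R)$ and $\mu$, and $j$ embeds $R$ into this restriction. ∎

### An incompactness property

Let $\langle g_u:u\in I\rangle$ be a nonempty family of functions from a set $T$ to an infinite cardinal $\gamma$. A set $S\subseteq T$ is *separated* if some $g_u$ is injective on $S$. It is *$\rho$-separated* if it is a union of at most $\rho$ separated sets. For $\rho\le\gamma$, a $\rho$-separated set has size at most $\gamma$.

**Definition.** The *width* $w(\gamma)$ is the least infinite cardinal $\rho$ for which there are functions $g_u:\gamma^+\to\gamma$, for $u<\rho$, such that every ordinal $\beta<\gamma^+$ is $\rho$-separated.

Singletons are separated, so $w(\gamma)\le\gamma$. Given a witness to $w(\gamma)=\rho$, the sets

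$$\{(u,v,g_u(\xi)):u,v<\rho\}\qquad(\xi<\gamma^+)$$

form an indexed family with no transversal, although every subfamily of size $\gamma$ has one. Thus $w(\gamma)<\gamma$ is a failure of compactness of the kind studied by Magidor and Shelah [10].

A witness in an inner model $W$ with $(\gamma^+)^W=\gamma^+$ remains a witness in $V$. Hence, for such $W$,

$$w(\gamma)\le w^W(\gamma). \tag{2}$$

## 3. Cardinal preservation produces incompactness

Throughout this section we assume the following.

* $j:M\to N$ is a nontrivial elementary embedding between inner models.
* $\kappa\ge\operatorname{crit}(j)$ is an uncountable cardinal.
* Either $\Omega=\mathrm{Ord}$, or $\Omega$ is a limit cardinal with $\operatorname{cf}(\Omega)>\kappa$ and $j(\Omega)=\Omega$.
* $M$ and $N$ are correct on $[\kappa,\Omega)$.

For $M=V$, the next lemma is essentially contained in Goldberg [4], and the idea of passing through $\theta^{+\omega+1}$ is his. The proof here avoids ultrapowers, so it applies to arbitrary $M$.

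**Lemma 2.** *Let $\theta\in[\kappa,\Omega)$ be regular. Suppose $\eta^{\aleph_0}\le\eta^+$ for every cardinal $\eta$ with $\theta\le\eta<j(\theta^{+\omega+1})$. Then there are $T\subseteq\theta$ and $A\in N$ with*

$$|T|=|A|^N=\theta\quad\text{and}\quad j[T]\subseteq A.$$

*Proof.* For regular $\sigma\in[\kappa,\Omega)$, let $\chi(\sigma)$ be the least $N$-cardinality of a set $A\in N$ that contains $j[T]$ for some $T\subseteq\sigma$ of size $\sigma$. Then $\sigma\le\chi(\sigma)\le j(\sigma)$, so $\chi(\sigma)$ is a cardinal. Moreover,

$$\operatorname{cf}(\chi(\sigma))=\sigma. \tag{3}$$

To see this, take witnesses $T,A$ and a bijection $e:A\to\chi(\sigma)$ in $N$. The set $e[j[T]]$ has size $\sigma$. By minimality, its intersection with any ordinal below $\chi(\sigma)$ has size less than $\sigma$. So it is cofinal in $\chi(\sigma)$ and has order type $\sigma$.

Put $\nu=\theta^{+\omega}$. We first show that $\chi(\nu^+)=\nu^+$. Otherwise $\chi=\chi(\nu^+)$ is singular by (3), and hence a limit cardinal. Fix $T,A,e$ as above for $\sigma=\nu^+$. Since $\nu$ has countable cofinality in $M$, there is an injection $F:\nu^+\to{}^\omega\nu$ in $M$. Let

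$$S=\bigcup_{\xi\in T}\operatorname{ran}F(\xi)\subseteq\nu .$$

Choose $T_0\subseteq T$ of size at most $\nu$ that gives the same union. By (3), there is a cardinal $\eta\in[\nu^+,\chi)$ with $e[j[T_0]]\subseteq\eta$. In $N$, define

$$B=\bigcup\{\operatorname{ran}j(F)(x):x\in A\cap j(\nu^+),\ e(x)<\eta\},$$

$$A'=\{x<j(\nu^+):\operatorname{ran}j(F)(x)\subseteq B\}.$$

We have $j(F)(j(\xi))=j\circ F(\xi)$ for all $\xi<\nu^+$. It follows that $j[S]\subseteq B$, and then that $j[T]\subseteq A'$. But $|B|\le\eta$ and $j(F)$ is injective, so

$$|A'|\le\eta^{\aleph_0}\le\eta^+<\chi .$$

This contradicts the minimality of $\chi$.

Now call a set $Z$ of ordinals *covered* if $j[Z]$ is contained in a member of $N$ of size at most $\nu^+$. Subsets of covered sets are covered, and so are their images under functions in $M$. We have just shown that some subset of $\nu^+$ of size $\nu^+$ is covered.

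Let $\alpha\in[\theta,\nu^+]$ be least such that some $Z\subseteq\alpha$ of size $\theta$ is covered. Then $\alpha$ is an $M$-cardinal, hence a cardinal. Also $|Z\cap\beta|<\theta$ for all $\beta<\alpha$, so $\operatorname{cf}(\alpha)=\theta$. The only cardinal of cofinality $\theta$ in $[\theta,\nu^+]$ is $\theta$. Thus $\alpha=\theta$, which gives $\chi(\theta)\le\nu^+$. By (3) and the same observation, $\chi(\theta)=\theta$. ∎

The next lemma turns such a cover into a family of separating functions.

**Lemma 3.** *Let $\delta\in(\kappa,\Omega)$ be a cardinal that is singular in $M$ and satisfies $j[\delta]\subseteq\delta$. Put*

$$\gamma=\begin{cases}\delta&\text{if }j(\delta)>\delta,\\ \delta^{+\operatorname{crit}(j)}&\text{if }j(\delta)=\delta.\end{cases}$$

*Suppose that $(\gamma^+)^\delta=\gamma^+$ and that the conclusion of Lemma 2 holds for $\theta=\gamma^+$. Then there are a set $T\subseteq\gamma^+$ of size $\gamma^+$ and a family of fewer than $\delta$ functions $g_u:T\to\gamma$ with the following property.*

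> *For every $s\in M$ with $|s|\le\delta$, the set $s\cap T$ is $\rho$-separated for some $\rho<\delta$.*

*Proof.* If $j(\delta)=\delta$, then $j(\delta^{+\alpha})=\delta^{+j(\alpha)}$ for all $\alpha\le\operatorname{crit}(j)$. So in both cases $j(\gamma)>\gamma$, and $j[\eta]\subseteq\eta$ for every cardinal $\eta\in[\delta,\gamma]$. Since $j(\gamma)$ is a limit cardinal of $N$, we have

$$\gamma^+<j(\gamma). \tag{4}$$

Let $X=X_\delta$.

*Step 1: $\gamma^+\cup\{\gamma^+\}\subseteq X$.* Let $c:\sigma\to\delta$ be increasing and cofinal, with $c\in M$ and $\sigma<\delta$. Then $\sup j[\sigma]<\delta$, so (1) shows that $\delta\in X$. Every cardinal in $[\delta,\gamma^+]$ has the form $(\delta^{+\alpha})^N$ for some $\alpha<\delta$, so it too belongs to $X$.

If $\eta\in[\delta,\gamma]$ is a cardinal and $\eta\subseteq X$, then Lemma 1, with $\mu=\eta$, gives $\eta^+\subseteq X$. Step 1 follows by induction on $\eta$.

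*Step 2: every partial function from $\delta$ to $\gamma^+$ that lies in $N$ belongs to $X$.* The set $P$ of these functions belongs to $X$. It has size at most $(\gamma^+)^\delta=\gamma^+$, so $|P|^N\le\gamma^+$. Thus $X$ contains a surjection from $\gamma^+$ onto $P$, and Step 1 gives $P\subseteq X$.

*Step 3: the functions.* By hypothesis, there are $T\subseteq\gamma^+$ of size $\gamma^+$ and an injection $e:A\to\gamma^+$ in $N$ with $j[T]\subseteq A$. By Step 1 and (4), for each $\xi\in T$ we can write

$$e(j(\xi))=j(f_\xi)(a_\xi),$$

where $a_\xi<\delta$ and $f_\xi:\delta\to\gamma$ belongs to $M$. Shrinking $T$ without changing its size, we may assume that $a_\xi$ has a constant value $a$. Define

$$g_u(\xi)=f_\xi(u)\qquad(u\le a,\ \xi\in T).$$

*Step 4: separation.* Let $s\in M$ have size at most $\delta$, and take an injection $p:s\to\delta$ in $M$. The partial function

$$h=(e\circ j(p)^{-1})\restriction\delta$$

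is injective and belongs to $N$. By Step 2, $h=j(H)(b)$ for some $H\in M$ and $b<\delta$. We may assume that every value $H(v)$ is an injective function.

Let $\xi\in s\cap T$. Since $j(p(\xi))<\delta$, we have

$$j(H)(b)\bigl(j(p(\xi))\bigr)=e(j(\xi))=j(f_\xi)(a).$$

As $a\le j(a)$ and $b\le j(b)$, elementarity gives $u\le a$ and $v\le b$ such that $H(v)(p(\xi))=f_\xi(u)$. Therefore $s\cap T$ is the union of the sets

$$S_{u,v}=\{\xi\in s\cap T: H(v)(p(\xi))=g_u(\xi)\}\qquad(u\le a,\ v\le b).$$

There are fewer than $\delta$ of these. On $S_{u,v}$, the function $g_u$ agrees with the injection $H(v)\circ p$, so $S_{u,v}$ is separated. ∎

## 4. Proof of Theorem A

Let $j:V\to N$ be nontrivial. Call a strong limit cardinal $\gamma$ a *jump* if $j[\gamma]\subseteq\gamma<j(\gamma)$. By (1), every jump has uncountable cofinality, and every strong limit cardinal of cofinality $\operatorname{crit}(j)$ that is closed under $j$ is a jump. The jumps therefore form a proper class, so it suffices to prove the second assertion of the theorem.

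Fix a jump $\kappa$, and put

$$\kappa_n=j^n(\kappa),\qquad\lambda=\sup_n\kappa_n,\qquad\Omega=\beth_{\lambda^+}.$$

Then $j(\lambda)=\lambda$. Also $j(\lambda^+)=(\lambda^+)^N\le\lambda^+$, so $j$ fixes $\lambda^+$. Similarly $j(\Omega)=(\beth_{\lambda^+})^N\le\Omega$, so $j$ fixes $\Omega$. Note that $\operatorname{cf}(\Omega)=\lambda^+$.

**Assume towards a contradiction that $N$ is correct on $[\kappa,\Omega)$.** Then Section 3 applies with $M=V$.

### 4.1. Blocks

The *block* of a jump $\gamma\in[\kappa,\Omega)$ is the interval $[\gamma,\sup_n j^n(\gamma))$. It is bounded in $\Omega$ and closed under $j$, and $j$ moves each of its elements.

Since $\gamma$ is a limit cardinal of uncountable cofinality, it is closed under $\eta\mapsto\eta^{+\omega+1}$. By elementarity and correctness, the same holds for each $j^n(\gamma)$. So the block is closed under this operation too.

For the block of the critical point, the next lemma is in [4]. Part (a) is a local form of Solovay's theorem, which we prove by a covering argument in the style of Viale [14].

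**Lemma 4.** *In the block of any jump $\gamma\in[\kappa,\Omega)$, the following hold.*

*(a) Every cardinal $\eta$ satisfies $\eta^{\aleph_0}\le\eta^+$.*

*(b) Every regular cardinal $\theta$ satisfies $\operatorname{cf}^N(\sup j[\theta])=\theta$ and $\sup j[\theta]<j(\theta)$.*

*(c) Every strong limit cardinal of $N$ is a strong limit cardinal.*

*Proof.* (a) We use induction on $\eta$. We have $\gamma^{\aleph_0}=\gamma$. If $\eta>\gamma$ has uncountable cofinality, every countable subset of $\eta$ is bounded, and the induction hypothesis gives $\eta^{\aleph_0}=\eta$.

Suppose $\eta=\sup_n\eta_n$ for cardinals $\eta_n\in[\gamma,\eta)$. Write each $\beta<\eta^+$ as $\bigcup_n D_n(\beta)$, where $|D_n(\beta)|\le\eta_n$. The cardinal $j(\eta^+)=j(\eta)^+$ is regular and larger than $\eta^+$. Hence $\beta^*=\sup j[\eta^+]<j(\eta^+)$, and for some $n$ the set

$$T=\{\xi<\eta^+:j(\xi)\in j(D_n)(\beta^*)\}$$

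has size $\eta^+$. If $t\subseteq T$ is countable, then $j(t)=j[t]\subseteq j(D_n)(\beta^*)$. By elementarity, $t\subseteq D_n(\beta)$ for some $\beta<\eta^+$. Thus

$$(\eta^+)^{\aleph_0}\le\eta^+\cdot\eta_n^{\aleph_0}=\eta^+ .$$

(b) By (a) and the closure properties of the block, Lemma 2 applies to $\theta$. Let $T$ and $A$ be as in that lemma. Replacing $A$ by its image under $j(p)$, where $p:T\to\theta$ is a bijection, we obtain $A\in N$ with

$$j[\theta]\subseteq A\quad\text{and}\quad|A|^N=\theta.$$

So $\operatorname{cf}^N(\sup j[\theta])\le\theta$. Equality holds because the cofinality in $V$ is $\theta$. Since $j(\theta)>\theta$ is regular in $N$, it follows that $\sup j[\theta]<j(\theta)$.

(c) With $A$ as in (b), the map $Y\mapsto j(Y)\cap A$ injects $\mathcal P(\theta)$ into $\mathcal P(A)\cap N$. So $2^\theta\le(2^\theta)^N$ for every regular $\theta$ in the block. This proves (c) above $\gamma$, and $\gamma$ itself is a strong limit. ∎

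Applying (c) inductively in the block $[\kappa,\lambda)$, we see that every $\kappa_n$ is a strong limit cardinal. Hence so is $\lambda$.

Let $C_0$ be the set of strong limit cardinals in $(\lambda,\Omega)$ that are closed under $j$. It is club in $\Omega$. By (1) and Lemma 4(b),

$$\text{every }\gamma\in C_0\text{ with }\kappa\le\operatorname{cf}(\gamma)<\lambda\text{ is a jump.} \tag{5}$$

**Lemma 5.** *Let $\mathcal K$ be a family of at most $\lambda$ subsets of $\Omega$, and suppose $K\in j(\mathcal K)$ is unbounded in $\Omega$. Then $K\cap(\gamma,j(\gamma))\neq\emptyset$ for arbitrarily large jumps $\gamma<\Omega$.*

*Proof.* Since $\operatorname{cf}(\Omega)=\lambda^+$, club many $\gamma\in C_0$ are limit points of every unbounded member of $\mathcal K$. Any such $\gamma$ of cofinality $\kappa^+$ is a jump by (5). By elementarity, $j(\gamma)$ is a limit point of $K$. ∎

### 4.2. Small width at jumps

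**Lemma 6.** *There is a set $C\subseteq C_0$, club in $\Omega$, such that $w(\gamma)<\gamma$ whenever $\gamma\in C$ and $\kappa\le\operatorname{cf}(\gamma)<\lambda$.*

*Proof.* Let $B$ be the set of infinite cardinals $\eta<\Omega$ with $\eta^{\aleph_0}>\eta^+$. If $B$ were unbounded, Lemma 5 with $\mathcal K=\{B\}$ would give some $\eta\in j(B)$ inside a block. The inequality $\eta^{\aleph_0}>\eta^+$ would hold in $N$, and hence in $V$ by correctness. This contradicts Lemma 4(a). So $B$ is bounded. Let $C$ be the part of $C_0$ above $\sup B$.

Let $\gamma\in C$ with $\kappa\le\operatorname{cf}(\gamma)<\lambda$. Every strong limit $\nu\in(\sup B,\gamma)$ of countable cofinality satisfies $2^\nu=\nu^{\aleph_0}=\nu^+$. By Silver's theorem $2^\gamma=\gamma^+$, so $(\gamma^+)^\gamma=\gamma^+$.

By (5), $\gamma$ is a jump. By Lemma 4(a), Lemma 2 applies to $\gamma^+$. We may therefore apply Lemma 3 with $\delta=\gamma$. It gives $T\subseteq\gamma^+$ of size $\gamma^+$ and fewer than $\gamma$ functions $g_u:T\to\gamma$ such that, for each $\beta<\gamma^+$, the set $T\cap\beta$ is $\rho$-separated for some $\rho<\gamma$. A single $\rho<\gamma$ works for unboundedly many $\beta$, and hence for all $\beta$. Identifying $T$ with $\gamma^+$ by its increasing enumeration, we obtain $w(\gamma)<\gamma$. ∎

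Applying $j$ to Lemma 6, we get

$$w^N(\eta)<\eta\quad\text{whenever }\eta\in j(C)\text{ and }\kappa_1\le\operatorname{cf}^N(\eta)<\lambda. \tag{6}$$

### 4.3. Uniformly small width inside a block

Put

$$\tau=\kappa_2^+=j(\kappa_1^+),\qquad a=\sup j[\tau],\qquad U=\{Y\subseteq\tau:a\in j(Y)\}.$$

By Lemma 4(b), $a<j(\tau)<\lambda$, so $U$ is an ultrafilter on $\tau$. It has two properties that we need.

* **(U1)** $\{\xi<\tau:\operatorname{cf}(\xi)\ge\kappa_1\}\in U$. Indeed, $\operatorname{cf}^N(a)=\tau>j(\kappa_1)$.
* **(U2)** If $r$ is regressive on a set in $U$, then $r$ is bounded below $\tau$ on a set in $U$. Indeed, $j(r)(a)<a$, so $j(r)(a)<j(\xi_0)$ for some $\xi_0<\tau$.

**Lemma 7.** *There are cardinals $\lambda<\delta<\gamma<\nu<j(\gamma)<\Omega$ and an increasing continuous sequence of cardinals $c:\tau\to\nu$, cofinal in $\nu$, such that*

1. *$j(\delta)=\delta$;*
2. *$\nu$ is a strong limit cardinal;*
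3. *$\{\xi<\tau:w(c(\xi))\le\delta\}\in U$.*

*Proof.* For a regular cardinal $\sigma$, a set $Y\subseteq\sigma$ and an ordinal $\delta$, let $K(\sigma,Y,\delta)$ be the set of strong limit cardinals $\nu<\Omega$ with the following property:

> There is an increasing continuous cofinal map $c:\sigma\to\nu$, whose values are cardinals above $\lambda$, such that $w(c(\xi))\le\delta$ for all $\xi\in Y$.

Write $K^N(\sigma,Y,\delta)$ for this set as computed in $N$.

*Claim. If $\nu<\Omega$ is a limit point of $C$ of cofinality $\tau$, then $\nu\in K^N(\tau,Y,\delta)$ for some $Y\in U\cap N$ and some $\delta<\nu$.*

We have $\nu=\sup j[\nu]$, so $\operatorname{cf}^N(\nu)=\tau$ by (1) and Lemma 4(b). The set $j(C)\cap\nu$ is closed in $\nu$ and contains the cofinal set $j[C\cap\nu]$. Hence $N$ contains an increasing continuous cofinal map $c:\tau\to j(C)\cap\nu$. The values of $c$, and $\nu$ itself, are strong limit cardinals of $N$ above $\lambda$.

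If $\xi<\tau$ and $\operatorname{cf}(\xi)\ge\kappa_1$, then $\operatorname{cf}^N(c(\xi))=\operatorname{cf}^N(\xi)$ lies in $[\kappa_1,\lambda)$. By (6) and the continuity of $c$, there is $r(\xi)<\xi$ with $w^N(c(\xi))\le c(r(\xi))$. By (U1) and (U2), there is $\xi_0<\tau$ such that

$$Y=\{\xi<\tau:w^N(c(\xi))\le c(\xi_0)\}\in U.$$

This set belongs to $N$, and the claim follows with $\delta=c(\xi_0)$.

Now apply Fodor's lemma along a club subset of $C$ of order type $\lambda^+$. Since $2^\tau<\lambda$, we obtain a single $Y\in U\cap N$ and a single $\delta<\Omega$ such that $K^N(\tau,Y,\delta)$ is unbounded in $\Omega$. Increasing $\delta$, we may assume that it belongs to $C$ and has countable cofinality. Then $j(\delta)=\delta$.

The family

$$\mathcal K=\{K(\kappa_1^+,Z,\delta):Z\subseteq\kappa_1^+\}$$

has size less than $\lambda$. Since $j$ fixes $\lambda$, $\delta$ and $\Omega$, and sends $\kappa_1^+$ to $\tau$, we have $K^N(\tau,Y,\delta)\in j(\mathcal K)$. By Lemma 5, there are a jump $\gamma\in(\delta,\Omega)$ and

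$$\nu\in K^N(\tau,Y,\delta)\cap(\gamma,j(\gamma)).$$

By Lemma 4(c), $\nu$ is a strong limit cardinal. Let $c\in N$ witness that $\nu\in K^N(\tau,Y,\delta)$. Its values are cardinals by correctness. By (2), $w(c(\xi))\le w^N(c(\xi))\le\delta$ for all $\xi\in Y$. ∎

### 4.4. The contradiction

Take $\delta,\gamma,\nu,c$ from Lemma 7. Put $X=X_\delta$ and $\mu=j(c)(a)$. Since $a<\lambda<\delta$, we have $\mu\in X$. By (1) and the continuity of $j(c)$,

$$\mu=\sup j[\nu]\ge j(\gamma)>\nu .$$

Also $\mu$ is an $N$-cardinal below $\Omega$. So it is a cardinal, and $(\mu^+)^N=\mu^+>\nu^+$.

Each element of $X\cap\mu$ lies below $j(\eta)$ for some $\eta<\nu$. It therefore has the form $j(f)(b)$ with $b<\delta$ and $f:\delta\to\eta$. As $\nu$ is a strong limit cardinal above $\delta$,

$$|X\cap\mu|\le\nu. \tag{7}$$

On the other hand, Lemma 1 with $\eta=\nu$ shows that $X\cap\mu^+$ has subsets of every order type in $[\nu,\nu^+)$. Hence there is a set $Z\subseteq X\cap\mu^+$ of size $\nu^+$. Since $\mu^+$ is regular and larger than $\nu^+$, we have $Z\subseteq\beta$ for some $\beta<\mu^+$.

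By clause 3 of Lemma 7 and the definition of $U$,

$$w^N(\mu)\le j(\delta)=\delta .$$

Since $\mu\in X\prec N$, there is a witnessing family $\langle g_u:u<\rho\rangle\in X$ of functions from $\mu^+$ to $\mu$, where $\rho\le\delta$. Each $g_u$ belongs to $X$, because $\delta\subseteq X$.

The ordinal $\beta$ is a union of at most $\delta$ separated sets. One of them meets $Z$ in a set $Z'$ of size $\nu^+$. Some $g_u$ is injective on $Z'$, and it maps $Z'$ into $X\cap\mu$. This contradicts (7), and Theorem A is proved. ∎

## 5. Proof of Theorem B

We need the following standard compactness argument.

**Lemma 8.** *Let $\varepsilon$ be strongly compact, let $\rho<\varepsilon$ be an infinite cardinal, and let $\langle g_u:u\in I\rangle$ be a nonempty family of at most $\rho$ functions on a set $S$. If every subset of $S$ of size less than $\varepsilon$ is $\rho$-separated, then so is $S$.*

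*Proof.* A set $x$ is $\rho$-separated exactly when there is a map $d:x\to I\times\rho$ such that $g_u$ is injective on $d^{-1}\{(u,v)\}$ for all $(u,v)$. Choose such a map $d_x$ for each $x\in\mathcal P_\varepsilon(S)$, and fix a fine $\varepsilon$-complete ultrafilter on $\mathcal P_\varepsilon(S)$. Let $d(\xi)$ be the value that $d_x(\xi)$ takes for almost all $x$. On any two points, $d$ agrees with some $d_x$. So $d$ witnesses that $S$ is $\rho$-separated. ∎

Suppose $j:M\to N$ is a counterexample to Theorem B. Fix an uncountable cardinal $\kappa\ge\operatorname{crit}(j)$ such that $M$ and $N$ are correct on $[\kappa,\mathrm{Ord})$. Section 3 applies with $\Omega=\mathrm{Ord}$.

Choose an increasing continuous sequence $\langle\delta_i:i<\kappa^+\rangle$ of cardinals above $\kappa^+$ such that each $\delta_{i+1}$ is strongly compact and larger than $j(\delta_i)$. Let $\delta$ be its supremum. Then $j[\delta]\subseteq\delta$ and $\operatorname{cf}(\delta)=\kappa^+<\delta$.

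We have $w(\delta)=\delta$. Otherwise Lemma 8 would make $\delta^+$ a union of fewer than $\delta$ sets, each of size at most $\delta$.

*The cardinal $\delta$ is singular in $M$.* This is a version of an argument of Shelah [11]. Suppose $\delta$ is regular in $M$. Then $M$ contains a sequence $\langle f_\xi:\xi<\delta^+\rangle$ of pairwise eventually different functions from $\delta$ to $\delta$. Put $g_i(\xi)=f_\xi(\delta_i)$ for $i<\kappa^+$.

Given $\beta<\delta^+$, take an injection $p:\beta\to\delta$ in $M$. By the regularity of $\delta$ in $M$, for each $\xi<\beta$ there is $d(\xi)<\delta$ such that

$$f_\xi(\alpha)\ne f_\zeta(\alpha)\quad\text{whenever }\alpha\ge d(\xi)\text{ and }p(\zeta)<p(\xi).$$

Then $g_i$ is injective on $\{\xi<\beta:d(\xi)\le\delta_i\}$, and these $\kappa^+$ sets cover $\beta$. Hence $w(\delta)\le\kappa^+$, a contradiction.

Define $\gamma$ from $\delta$ as in Lemma 3. By Solovay's theorem, every regular $\theta>\delta$ satisfies $\theta^{<\delta}=\theta$, and therefore

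$$\theta^\delta=(\theta^{<\delta})^{\operatorname{cf}(\delta)}=\theta .$$

So Lemma 2 applies to $\gamma^+$, and the hypotheses of Lemma 3 hold. Fix $T$ and the functions $g_u:T\to\gamma$ given by that lemma.

Call $s\subseteq\gamma^+$ *small* if $s\cap T$ is $\rho$-separated for some $\rho<\delta$. We show by induction on $\theta=|s|$ that every $s\subseteq\gamma^+$ in $M$ is small. Lemma 3 gives this for $\theta\le\delta$.

Suppose $\theta>\delta$. Take a bijection $b:\theta\to s$ in $M$. By induction, $b[\alpha]$ is small for every $\alpha<\theta$. There are two cases.

* **$\theta$ is a limit cardinal.** Then $\theta=\delta^{+\zeta}$ for a limit ordinal $\zeta\le\operatorname{crit}(j)$. So $\operatorname{cf}(\theta)\le\kappa<\operatorname{cf}(\delta)$. Thus $s$ is a union of fewer than $\operatorname{cf}(\delta)$ small sets, and is small.

* **$\theta$ is a successor cardinal.** There is a single infinite cardinal $\rho<\delta$ such that $b[\alpha]\cap T$ is $\rho$-separated for unboundedly many $\alpha<\theta$, and hence for all $\alpha<\theta$. We may take $\rho$ to be at least the number of functions $g_u$. Choose a strongly compact $\varepsilon\in(\rho,\delta)$. Every subset of $s$ of size less than $\varepsilon$ lies in some $b[\alpha]$. By Lemma 8, $s$ is small.

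In particular, $\gamma^+$ is small. So $T$ is a union of fewer than $\delta$ sets, each of size at most $\gamma$. This contradicts $|T|=\gamma^+$, and Theorem B is proved. ∎

## 6. Concluding remarks

Unlike Kunen's contradiction, the one in Theorem A cannot be located at $\lambda^+$, assuming the axiom I2 is consistent. Suppose $j:V\to N$ has critical point $\kappa$ and $V_\lambda\subseteq N$. For $\alpha<\kappa$ we have

$$\lambda^{+\alpha}\le j(\lambda^{+\alpha})=(\lambda^{+\alpha})^N\le\lambda^{+\alpha}.$$

Thus $\lambda^{+\kappa}$ is closed under $j$, and the proof of Lemma 1 shows that $N$ computes its successor correctly. So $N$ is correct about all cardinals up to $\lambda^{+\kappa+1}$. Theorem A says that it must make a mistake below $\beth_{\lambda^+}$.

We do not know whether the large cardinal hypothesis can be removed from Theorem B. Lemma 3 produces its separating functions in $V$, and the proof of Theorem A applies $j$ to them. For an arbitrary embedding $j:M\to N$, they need not belong to $M$.
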